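# The optimal invariance principle for polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a sum of independent centred random vectors in $\mathbb R^k$ whose entries are bounded by $\delta$, where each coordinate of the sum has variance one. We show that its distribution function is within $C\delta g\log(ek)$ of the Gaussian one, where $g\le C\sqrt{\log(ek)}$ is the Gaussian width. The covariance is arbitrary. This removes the last extra logarithmic factor from the best known bound and proves a conjecture of Chernozhukov, Chetverikov, Kato and Koike. As a consequence we determine, up to absolute constants, the worst-case error in the Harsha–Klivans–Meka invariance principle under $\ell_p$ regularity, for every $p>2$.

## 1. Introduction

Let $K=\{x\in\mathbb R^n:\langle w_j,x\rangle\le\theta_j,\ j\le k\}$, where $\|w_j\|_2=1$. For a law $\mu$ on $\mathbb R$ with mean 0 and variance 1, put
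$$\operatorname{err}_\mu(K)=\big|\mu^{n}(K)-N(0,I_n)(K)\big|.$$
Call $K$ *$\varepsilon$-regular* if $\|w_j\|_4^2\le\varepsilon$ for all $j$. For such $K$, Harsha, Klivans and Meka [HKM] proved
$$\operatorname{err}_\mu(K)\le C_\mu(\log k)^{8/5}\,(\varepsilon\log(1/\varepsilon))^{1/5}$$
whenever $\mu$ is hypercontractive (equivalently, subgaussian) and has third moment zero.

### Previous results

Later work uses a more general setting. Write $\|\cdot\|=\|\cdot\|_\infty$. Let $\xi_1,\dots,\xi_n\in\mathbb R^k$ be independent and centred, with
$$\|\xi_i\|\le\delta,\qquad S=\sum_i\xi_i,\qquad \Sigma=\operatorname{Cov}S,\qquad \Sigma_{jj}=1.\tag{1}$$
Let $G\sim N(0,\Sigma)$, $g=\mathbb E\|G\|$, and
$$\rho=\sup_{\theta\in\mathbb R^k}|\mathbb P(S\le\theta)-\mathbb P(G\le\theta)|.$$

For $\delta\asymp n^{-1/2}$ and arbitrary $\Sigma$, the bound on $\rho$ was improved, up to logarithms, to $n^{-1/6}$ [CCK17], $n^{-1/4}$ [CCKK22] and $n^{-1/3}$ [GZ]. In November 2026 it reached $n^{-1/2}$ [LM, CCKK26]. The best known bound, due to Chernozhukov, Chetverikov, Kato and Koike [CCKK26, Theorem 1 and Proposition G.1], is
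$$\rho\le C\,\delta g\log(ek)\,\sqrt{\min\{D,\log(ek)\}},\qquad D=1+\log_+\frac1{\delta\sqrt{\log(ek)}}.\tag{2}$$
They give examples with error at least of order $\delta g\log(ek)$, and pose the removal of the square-root factor as a conjecture. The rate $\delta\log^{3/2}(ek)$ was known under nondegeneracy assumptions: a lower bound on the least eigenvalue of $\Sigma$ [AL], or a gap in the pairwise correlations [CCKK26].

### New results

**Theorem 1.** *Under (1), with no further assumption on $\Sigma$,*
$$\rho\le C\,\delta\,g\,\log(ek)\le C'\delta\log^{3/2}(ek),$$
*where $C$ and $C'$ are absolute constants.*

Applying this to the vectors $(\xi_i,-\xi_i)$ gives the same bound over all rectangles, which is the conjectured statement. For the problem of [HKM] we obtain the exact order of the error.

**Theorem 2.** *Let $k\ge2$, $2<p\le\infty$ and $0<\kappa\le1$. Let $K$ range over all intersections of at most $k$ halfspaces, in any dimension, whose unit normals satisfy $\|w_j\|_p\le\kappa$. If $\mu$ is uniform on $\{-1,1\}$, then*
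$$\sup_K\operatorname{err}_\mu(K)\asymp\min\big\{1,\ \kappa\,(\log k)^{3/2-1/p}\big\},$$
*with absolute constants. For $p<\infty$, the upper bound holds for every subgaussian $\mu$ with mean 0 and variance 1, with a constant depending on $\mu$ and $p$.*

Taking $p=4$, the bound of [HKM] improves to
$$C_\mu\,\varepsilon^{1/2}(\log k)^{5/4}.$$
This is optimal, and the third-moment hypothesis is not needed. Fourth-moment bounds of this order appear in [CCKK22, CCKK26] under envelope conditions, so the main advance is Theorem 1.

### Method and credit

We compare the two laws on a smoothed orthant indicator whose negated partial derivatives are log-concave. Log-concavity bounds the interpolation error by a Fisher information plus a divergence term. Estimating these separately at each smoothing scale loses a logarithm.

Two new steps avoid this loss. First, we move the thresholds adaptively, so that the interpolation *gains* a fixed multiple of the same Fisher information (Section 4). Second, we integrate the divergence term by parts against the whole sum, including its non-Gaussian part (Proposition 7).

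Several other ingredients come from earlier work. Log-concave facet functions and their curvature are used in [LM]. Our interpolation is a variant of the calibrated dropout path of [AL]. Logistic smoothing, direct boundary estimates and angle-weighted ridge estimates are used in [CCKK26]. The normal-cone argument in Lemma 10 is Nazarov's [N], applied to ridges as in [FKLZ].

Besides the Bernstein and Hoeffding inequalities, we use two known results. The first is Prékopa's theorem [P] that marginals of log-concave functions are log-concave. The second is that, under (1),
$$\mathbb E\|S\|\le C\,(g+\delta\log(ek)).\tag{3}$$
This follows from Bernstein's inequality and two-distance chaining [T, Theorem 2.2.23] on $\{0,\pm e_1,\dots,\pm e_k\}$. The $\gamma_2$ term is $O(g)$ by the majorizing measure theorem [T, Theorem 2.4.1], and the $\gamma_1$ term is $O(\delta\log(ek))$.

## 2. Normalization and anti-concentration

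We may assume that $\Sigma$ is invertible. Otherwise, replace $S$ by $\sqrt{1-u^2}\,S+u\sum_j\epsilon_je_j$, with independent signs $\epsilon_j$, and let $u\downarrow0$. The limiting Gaussian distribution function is continuous, so the bound passes to the limit.

Let $\eta\ne0$ be a real number whose modulus is a sufficiently small absolute constant, and put $a=\eta^2$. We will use both signs of $\eta$. **In Sections 2–6, the constants in $\lesssim$ and $O(\cdot)$ are absolute and do not depend on $\eta$.**

Multiply the summands by $a/\delta$, keeping $G\sim N(0,\Sigma)$. Then
$$\|\xi_i\|\le a,\qquad \operatorname{Cov}S=\tau\Sigma,\qquad \tau=(a/\delta)^2.$$
Put $L=10+\log k$ and $\gamma=g/\sqrt\tau$, and fix $\theta$. It suffices to prove
$$|\mathbb P(S\le\theta)-\mathbb P(\sqrt\tau G\le\theta)|\lesssim\gamma L.\tag{4}$$
Since $g\ge\sqrt{2/\pi}$, we may assume $\sqrt\tau\ge L$. Then (3) gives $\mathbb E\|S\|\lesssim g\sqrt\tau$.

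Let $F(x)=\log\sum_je^{x_j}$ and $\pi_j(x)=e^{x_j-F(x)}$. Note that $0\le F(x)-\max_jx_j\le\log k$ and $F(x+\lambda\mathbf 1)=F(x)+\lambda$.

**Lemma 1.** *Let $Z$ be a sum of independent centred vectors $\zeta_i$ with $\|\zeta_i\|\le1$ and of an independent centred Gaussian vector. If $\operatorname{Var}Z_j\ge\sigma^2>0$ for all $j$, then for every $x$,*
$$\mathbb P(|F(x+Z)|\le1)\lesssim\sigma^{-2}\,\mathbb E\|Z\|.$$

*Proof.* Let $\hat F=\log(1+e^F)$, $\hat\pi_0=e^{-\hat F}$ and $\hat\pi_j=\partial_j\hat F$. With $u_0=0$,
$$\nabla^2\hat F(u,u)=\sum_{0\le j<l\le k}\hat\pi_j\hat\pi_l(u_j-u_l)^2\ge\hat\pi_0\sum_{j\ge1}\hat\pi_ju_j^2 .$$
Each $\hat\pi_j$ changes by a bounded factor under a shift of norm at most 1. Independence and centring therefore give
$$\begin{aligned}\mathbb E\langle\zeta_i,\nabla\hat F(x+Z)\rangle&=\mathbb E\langle\zeta_i,\nabla\hat F(x+Z)-\nabla\hat F(x+Z-\zeta_i)\rangle\\&\gtrsim\sum_{j\ge1}\mathbb E\zeta_{ij}^2\;\mathbb E(\hat\pi_0\hat\pi_j)(x+Z).\end{aligned}$$
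Integration by parts gives the same lower bound for the Gaussian summand. Summing, and using $\|\nabla\hat F\|_1\le1$, we get $\mathbb E\|Z\|\gtrsim\sigma^2\,\mathbb E[\hat\pi_0(1-\hat\pi_0)](x+Z)$. This proves the lemma, since $\hat\pi_0=1/(1+e^F)$. ∎

**The interpolation.** For $t\in[0,1]$ put $s=\tau(1-t)$. Let $\alpha_i\in\{0,1,2\}$ be i.i.d., with
$$p_1=\mathbb P(\alpha_i=1)=t^2,\qquad p_2=\mathbb P(\alpha_i=2)=t(1-t)/4 .$$
Then
$$\mathbb E\alpha_i^2=t,\qquad \tfrac{d}{dt}\mathbb E\alpha_i^3=2(1-t).\tag{5}$$
Take $(\alpha_i)$, $(\xi_i)$ and $G$ independent, and from now on let $Z=\sum_i\alpha_i\xi_i$. The vector $Z+\sqrt sG$ equals $\sqrt\tau G$ at $t=0$ and $S$ at $t=1$.

Write $G_j=\langle\nu_j,Y\rangle$, where $Y\sim N(0,I_k)$ and the $\nu_j$ are linearly independent unit vectors. Let $\Pi_{jl}$ be the orthogonal projection onto $\operatorname{span}(\nu_j,\nu_l)$. Define
$$M=\max_{j<l}\frac{|Z_j+Z_l|}{\sqrt{\tau(1+\Sigma_{jl})}+\sqrt L},\qquad W=\sqrt L+M+\max_{j<l}\|\Pi_{jl}Y\|_2,$$
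with empty maxima equal to 0. Bernstein's inequality and a union bound give $\mathbb EW^6\lesssim L^3$.

**Lemma 2.** *For $H\ge1$ and $r\in\{0,1,\dots,6\}$,*
$$\mathbb E\big[W^re^{-|F(Z+\sqrt sG-\theta)|/H}\big]\lesssim\gamma HL^{r/2},\qquad \mathbb E\,e^{-|Z_j+\sqrt sG_j-\theta_j|/H}\lesssim\gamma H .$$

*Proof.* Split $[n]$ into two sets, each carrying at least a third of every variance $\sum_i\mathbb E\xi_{ij}^2$. Such a split exists: by Hoeffding's inequality, a random split fails with probability at most $2k\exp(-\tau/(18a^2))<1$. Also write $Y$ as a sum of two independent $N(0,I_k/2)$ vectors. This decomposes $(Z,Y)$ into two independent centred halves.

The contribution of either half to $Z+\sqrt sG$ has coordinate variances at least $\tau/3$. By convexity, its expected norm is at most $2\mathbb E\|S\|+g\sqrt\tau\lesssim g\sqrt\tau$. Apply Lemma 1 to this half and sum over unit intervals. Conditionally on the other half, the first exponential then has mean $O(\gamma H)$.

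Now $W-\sqrt L$ is a seminorm of $(Z,Y)$. So $W^r\lesssim W_1^r+W_2^r$, where $W_1,W_2$ are the corresponding quantities for the two halves, and $\mathbb EW_m^r\le\mathbb EW^r$ by Jensen's inequality. This proves the first bound, uniformly in $\theta$. For the second, let $\theta_l\to\infty$ for all $l\neq j$. ∎

## 3. Facet functions

Let $\ell(u)=(4L)^{-1}\operatorname{sech}^2(u/2L)$, the logistic density of scale $L$. It satisfies $|(\log\ell)'|\le1/L$ and $\ell(u)\le e^{-|u|/L}/L$. Define
$$f^0(y)=\frac1{1+e^{F(y)/L}},\qquad q_j^0=-\partial_jf^0=\pi_j\,\ell(F).$$
Suppressing the dependence on $s$, put
$$f(y)=\mathbb Ef^0(y+\sqrt sG),\qquad q_j=-\partial_jf,\qquad \psi_j=\log q_j,\qquad \varphi(u)=\mathbb E\,\ell(u+\sqrt sG_1).$$
Thus $\varphi$ is the function $q_1$ in dimension one, with the same value of $L$.

Write $q_j^0(y)=e^{y_j-V(y)}$, where $V=\chi\circ F$ and $\chi(u)=u-\log\ell(u)$. We have $\chi'(u)=1+L^{-1}\tanh(u/2L)\in[0.9,1.1]$ and $|\chi'''|\le\chi''\le\chi'$. Also,
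$$\nabla^2V(u,u)=\chi'(F)\operatorname{Var}_\pi u+\chi''(F)(\mathbb E_\pi u)^2 .$$
The derivative of this expression in a direction $h$ is
$$\chi''\,\mathbb E_\pi h\operatorname{Var}_\pi u+\chi'\operatorname{Cov}_\pi\!\big(h,(u-\mathbb E_\pi u)^2\big)+\chi'''\,\mathbb E_\pi h\,(\mathbb E_\pi u)^2+2\chi''\,\mathbb E_\pi u\operatorname{Cov}_\pi(h,u).$$
Hence
$$0\le\nabla^2V(u,u)\le2\,\mathbb E_\pi u^2,\qquad|\nabla^3V(h,u,u)|\lesssim\|h\|\,\nabla^2V(u,u).\tag{6}$$

By Prékopa's theorem, the quadratic form $d_j=-\nabla^2\psi_j$ is nonnegative. Define
$$B_j(u)=(\partial_u\psi_j)^2+d_j(u),\qquad \mathbf n_j=\Sigma e_j,\qquad T_ju=u-u_j\mathbf n_j .$$
We call $u_j\mathbf n_j$ the *normal* part of $u$ and $T_ju$ its *tangential* part. Note that $\|\mathbf n_j\|=1$, that $(T_ju)_j=0$, and that $T_jG$ is independent of $G_j$. For $s>0$ let
$$b_j=\log\frac{e}{\sqrt s\,q_j},\qquad N_j=\min\{1,\sqrt{b_j/s}\},\qquad \|h\|_q^2=\sum_jq_jh_j^2 .$$

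**Lemma 3.** *The following hold at every point $y$, for $s>0$. Part (a) also holds for $s=0$.*

(a) $q_j(y)\le\varphi(y_j)$, $\ |\partial_h\psi_j|\le3\|h\|$, $\ B_j(h)\lesssim\|h\|^2$, and $\sum_jq_jB_j(h)\lesssim\|h\|_q^2$.

(b) $|\nabla^2q_j(u,v)|\le q_j\sqrt{B_j(u)B_j(v)}$, and $|\nabla^3q_j(h,u,v)|\lesssim\|h\|\,q_j\sqrt{B_j(u)B_j(v)}$.

(c) $b_j\ge1$, $\ |\partial_{\mathbf n_j}^rq_j|\lesssim q_jN_j^r$ for $r\le4$, and $|\nabla^3q_j(u,\mathbf n_j,\mathbf n_j)|\lesssim q_jN_j^2\sqrt{B_j(u)}$.

(d) *Each of $q_j$, $B_j(u)$ and $N_j$ changes by at most a constant factor when $y$ moves by at most 1 in norm.*

*Proof.* Let $\mathbb E_j$ denote expectation over $G$ weighted by $q_j^0(y+\sqrt sG)/q_j(y)$.

(a) Since $\chi$ is increasing and $F(y)\ge y_j$, we have $q^0_j(y)\le\ell(y_j)$. Next, $\partial_h\psi_j=h_j-\mathbb E_j\partial_hV$ and $d_j(h)\le\mathbb E_j\nabla^2V(h,h)$. So $|\partial_h\psi_j|\le3\|h\|$ and
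$$B_j(h)\lesssim h_j^2+\sum_lh_l^2\,\mathbb E_j\pi_l .$$
The last claim follows from $\sum_jq_j\mathbb E_j\pi_l=q_l$.

(b) If $\|h\|$ is a small enough constant, (6) shows that
$$q_j^0+\partial_hq_j^0=q_j^0\,(1+h_j-\partial_hV)$$
is positive and log-concave. By Prékopa's theorem, so is its Gaussian average $q_j(1+\partial_h\psi_j)$. Thus
$$\frac{\nabla^3\psi_j(h,u,u)}{1+\partial_h\psi_j}\le d_j(u)+\frac{d_j(h,u)^2}{(1+\partial_h\psi_j)^2}\lesssim d_j(u),$$
where we used $d_j(h,u)^2\le d_j(h)d_j(u)$. Replacing $h$ by $-h$, scaling and polarizing give, for all $h$,
$$|\nabla^3\psi_j(h,u,v)|\lesssim\|h\|\sqrt{d_j(u)d_j(v)}.\tag{7}$$
Now differentiate $q_j=e^{\psi_j}$, and use (a), (7) and Cauchy–Schwarz for $d_j$.

(c) Since $q_j^0(y)\le\ell(y_j)$ and $\int\ell=1$,
$$1\le\mathbb E_je^{G_j^2/2}\le(\sqrt{2\pi s}\,q_j)^{-1}.$$
So $b_j\ge1$ and $\mathbb E_j|G_j|^r\lesssim b_j^{r/2}$ for $r\le4$. With $\mathrm{He}_r$ the Hermite polynomial, Gaussian integration by parts gives
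$$|\partial_{\mathbf n_j}^rq_j|=s^{-r/2}q_j\,|\mathbb E_j\mathrm{He}_r(G_j)|\lesssim q_j(b_j/s)^{r/2}.$$
Direct differentiation of $q_j^0$ also gives $|\partial_{\mathbf n_j}^rq_j|\lesssim q_j$. This proves the second claim.

The third claim follows from (a) and (b) if $N_j=1$. Otherwise $1/s\le N_j^2$. Let
$$Q(y,\sigma)=\mathbb Eq_j^0\big(y+\sqrt\sigma\,G_j\mathbf n_j+\sqrt s\,T_jG\big).$$
The function $(u,\sigma)\mapsto u^2/\sigma$ is jointly convex for $\sigma>0$. By Prékopa's theorem, $\Theta=\log(\sqrt\sigma\,Q)$ is therefore jointly concave in $(y,\sigma)$. Since $\partial_\sigma Q=\frac12\partial_{\mathbf n_j}^2Q$, the second claim gives $|\partial_\sigma^2\Theta|\lesssim N_j^4$ at $\sigma=s$. Cauchy–Schwarz for $-\nabla^2\Theta$ yields
$$\big|\partial_u(\partial_{\mathbf n_j}^2q_j/q_j)\big|=2|\partial_u\partial_\sigma\Theta|\lesssim N_j^2\sqrt{d_j(u)}.$$
The third claim follows by the product rule.

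(d) By (a), $\psi_j$ and $b_j$ change by at most 3, and $b_j\ge1$. By (a) and (7), $|\partial_hB_j(u)|\lesssim\|h\|B_j(u)$. ∎

We use (d) without further comment to bound Taylor remainders by quantities at the base point. Errors will be measured by the quadratic forms
$$\beta_j(u)=B_j(T_ju)+u_j^2N_j^3 .$$
The third power matters. On average $N_j\lesssim\min\{1,\sqrt{L/s}\}$, and the cube of this bound is integrable over $s\in(0,\infty)$, while its square is not.

**Lemma 4.** *For every $h$, $\ \sum_jq_j\beta_j(h)\lesssim\|h\|_q^2$. If $\|u\|,\|v\|,\|w\|\le4a$, then*
$$B_j(u)\lesssim B_j(T_ju)+u_j^2N_j^2,\tag{8}$$
$$\big(B_j(u)+u_j^2N_j^2\big)\big(B_j(v)+v_j^2N_j^2\big)\lesssim a^2\big(\beta_j(u)+\beta_j(v)\big),\tag{9}$$
$$|\nabla^3q_j(u,v,w)|\lesssim a\,q_j\big(\beta_j(u)+\beta_j(v)+\beta_j(w)\big).\tag{10}$$

*Proof.* Lemma 3(c) gives $B_j(\mathbf n_j)\lesssim N_j^2$. This implies (8). It also implies $\beta_j(h)\lesssim B_j(h)+h_j^2$, which gives the first claim.

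For (9), apply (8) and expand. Every term in either factor is $O(a^2)$, and $u_j^2v_j^2N_j^4\lesssim a^2u_j^2N_j^3$.

For (10), split each argument into its tangential and normal parts. Terms with at least two tangential arguments are covered by Lemma 3(b). By Lemma 3(c), a term whose only tangential argument is $T_ju$ is
$$\lesssim q_j\sqrt{B_j(T_ju)}\,|v_jw_j|N_j^2\lesssim aq_j\sqrt{\beta_j(u)\beta_j(v)}.$$
The purely normal term is $\lesssim q_j|u_jv_jw_j|N_j^3\lesssim aq_j\sqrt{\beta_j(u)\beta_j(v)}$. ∎

## 4. Moving the thresholds

For $s\ge0$ and $x\in\mathbb R^k$, let $z=z(x)$ solve
$$z_j=\eta\log\frac{q_j(x+z)}{\varphi(x_j)},\qquad j\le k,\tag{11}$$
and put $y=y(x)=x+z$. The right side of (11) is a contraction in $z$, with constant $3|\eta|$. So the solution exists, is unique, is continuous in $(s,x)$, and is smooth for $s>0$.

Let $r_j=q_j(y)/\varphi(x_j)$. Lemma 3(a) gives $\log r_j\le|z_j|/L=|\eta||\log r_j|/L$, which forces $r_j\le1$. Hence
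$$\eta z_j\le0,\qquad q_j(y)\le q_j(y)e^{|z_j|}=\varphi(x_j)\,r_j^{1-|\eta|}\le\varphi(x_j).\tag{12}$$
Applying Lemma 3(c,d) in dimension one, and using $\varphi(x_j)\ge q_j(y)$, we obtain
$$|\varphi^{(r)}(x_j+u)|\lesssim\varphi(x_j)N_j(y)^r\qquad(|u|\le1,\ r\le4).\tag{13}$$

Define
$$\mathcal L(x,z)=f(x+z)+\eta\sum_j\varphi(x_j)e^{z_j/\eta},\qquad U(x)=\mathcal L(x,z(x))=f(y)+\eta\sum_jq_j(y).$$
Equation (11) says exactly that $\nabla_z\mathcal L(x,z(x))=0$. For fixed $z$, the function $\mathcal L$ solves the heat equation with covariance $\Sigma$. Therefore
$$\partial_sU(x)=\tfrac12\big\langle\Sigma,(\nabla_x^2\mathcal L)(x,z(x))\big\rangle.\tag{14}$$

In the following definitions, all facet quantities are evaluated at $y(x)$:
$$D_j(w)=\partial_w\psi_j(y)-w_j(\log\varphi)'(x_j),\qquad \mathcal I_x(w)=\|D(w)\|_q^2,\qquad \mathcal E_x(w)=\mathcal I_x(w)+\sum_jq_j\beta_j(w).$$

**Lemma 5.** *Let $s>0$, $\|v\|,\|w\|\le2a$, and $h=z(x+w)-z(x)$. Then:*

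(a) $\|h\|\lesssim|\eta|a$, $\ \|h\|_q^2\lesssim\eta^2\mathcal E_x(w)$, and $\sum_jq_j\beta_j(w+h)\lesssim\mathcal E_x(w)$.

(b) $U(x+w)=\mathcal L(x+w,z(x))-\frac\eta2\mathcal I_x(w)+O(\eta^2\mathcal E_x(w))$.

(c) $\mathcal I_{x+w}(v)\lesssim\mathcal I_x(v)+a^2(\mathcal E_x(v)+\mathcal E_x(w))$.

*Proof.* (a) By (11),
$$h_j/\eta=\psi_j(y+w+h)-\psi_j(y)-\log\varphi(x_j+w_j)+\log\varphi(x_j).$$
So $\|h\|\le|\eta|(4\|w\|+3\|h\|)$, which gives the first claim. Taylor's theorem, (13) and (9) give
$$|h_j/\eta-D_j(w)|\lesssim\sqrt{B_j(h)}+B_j(w)+w_j^2N_j^2\lesssim\sqrt{B_j(h)}+a\sqrt{\beta_j(w)}.$$
Thus $\|h/\eta-D(w)\|_q\lesssim\|h\|_q+a\sqrt{\mathcal E_x(w)}$. Also $\|h\|_q\le|\eta|\big(\|h/\eta-D(w)\|_q+\sqrt{\mathcal E_x(w)}\big)$. For small $|\eta|$, these imply
$$\|h/\eta-D(w)\|_q\lesssim|\eta|\sqrt{\mathcal E_x(w)}.\tag{15}$$
The second claim follows, and the third then follows from Lemma 4.

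(b) Expand $\mathcal L(x+w,\cdot)$ about its critical point $z+h$. For some $\lambda\in[0,1]$,
$$\mathcal L(x+w,z)-U(x+w)=\tfrac12\nabla^2f(y+w+\lambda h)(h,h)+\frac1{2\eta}\sum_j\varphi(x_j+w_j)e^{(z_j+\lambda h_j)/\eta}h_j^2 .$$
Since $\nabla^2f(h,h)=-\sum_jh_j\partial_hq_j$, Lemma 3(a) shows that the first term is $O(\|h\|_q^2)=O(\eta^2\mathcal E_x(w))$. The coefficient of $h_j^2$ in the sum is $q_j(y)(1+O(a))$. Finally, (15) gives $\|h/\eta\|_q^2=\mathcal I_x(w)+O(|\eta|\mathcal E_x(w))$.

(c) When $x$ is replaced by $x+w$, the square of the change in $D_j(v)$ is
$$\lesssim B_j(v)B_j(w+h)+v_j^2w_j^2N_j^4\lesssim a^2\big(\beta_j(v)+\beta_j(w+h)\big).$$
Multiply by $q_j$, sum over $j$, and use (a). ∎

## 5. The interpolation inequality

From now on
$$x=Z-\theta,\qquad x^{(i)}=x-\alpha_i\xi_i,\qquad \Psi(t)=\mathbb E\,U(x),$$
where $U$ is taken at $s=\tau(1-t)$. Since $Z$ is bounded, $\Psi$ is continuous on $[0,1]$ and continuously differentiable on $(0,1)$. Fix $t\in(0,1)$.

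Let $\xi_i'$ be copies of the $\xi_i$, independent of everything else. For a family of quadratic forms $\mathcal Q_x$, put
$$\overline{\mathcal Q}=\frac1\tau\sum_i\mathbb E\,\mathcal Q_{x^{(i)}}(\xi_i'),\qquad \widetilde{\mathcal Q}=\frac1\tau\sum_i\mathbb E\,\mathcal Q_x(\xi_i')=\mathbb E\,\mathcal Q_x(G).$$
Define also
$$\mathcal B_x(w)=\sum_jq_jB_j(T_jw),\qquad \mathcal R^r_x(w)=\sum_jq_jN_j^rw_j^2,\qquad R_r=\widetilde{\mathcal R^r}=\mathbb E\sum_jq_jN_j^r .$$
Then $\mathcal E=\mathcal I+\mathcal B+\mathcal R^3$. Since $\|y(x)-y(x^{(i)})\|\le1$,
$$\overline{\mathcal B}\lesssim\widetilde{\mathcal B},\qquad\overline{\mathcal R^r}\lesssim R_r .\tag{16}$$

**Proposition 6.** $\displaystyle\quad\frac{\Psi'(t)}\tau=-\frac\eta2\,\overline{\mathcal I}+O\big(\eta^2\,\overline{\mathcal E}+(1-t)R_2\big).$

*Proof.* By (14),
$$\Psi'(t)=\sum_i\mathbb E\Big[\sum_{m=1}^2p_m'(t)\big(U(x^{(i)}+m\xi_i)-U(x^{(i)})\big)-\tfrac12(\nabla_x^2\mathcal L)(x,z(x))(\xi_i',\xi_i')\Big].\tag{17}$$
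Fix $i$, condition on $x^{(i)}$, and evaluate all forms at $x^{(i)}$. Let $z=z(x^{(i)})$ and $\Lambda(w)=\mathcal L(x^{(i)}+w,z)$. We have $\partial_uf=-\sum_ju_jq_j$. So (8), (10), (13) and Lemma 3(b) give, for $\|u\|,\|v\|,\|w\|\le2a$,
$$|\nabla^3\Lambda(0)(u,u,u)|\lesssim a\big(\mathcal B(u)+\mathcal R^2(u)\big),\qquad |\nabla^4\Lambda(w)(u,u,v,v)|\lesssim a^2\big(\mathcal E(u)+\mathcal E(v)\big).\tag{18}$$

Apply Lemma 5(b), and expand $\Lambda$ to third order. By (5), (18) and $a=\eta^2$, the sum over $m$ in (17) has conditional mean
$$\tfrac12\mathbb E\nabla^2\Lambda(0)(\xi_i,\xi_i)-\tfrac\eta2\mathbb E\,\mathcal I(\xi_i)+O\big(\eta^2\,\mathbb E\,\mathcal E(\xi_i)+(1-t)\,\mathbb E\,\mathcal R^2(\xi_i)\big).$$

For the last term of (17), let $w=\alpha_i\xi_i$, $v=\xi_i'$ and $h=z(x)-z$. Along the segment from $z$ to $z+h$, Lemma 3(b), (13) and (9) give
$$|\partial_{z_j}\nabla_x^2\mathcal L(v,v)|\lesssim q_j\big(B_j(v)+v_j^2N_j^2\big)\lesssim aq_j\sqrt{\beta_j(v)}.$$
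Replacing $z(x)$ by $z$ therefore costs
$$O\big(a\|h\|_q\sqrt{\mathcal E(v)}\big)=O\big(a(\mathcal E(w)+\mathcal E(v))\big).$$
What remains is $-\frac12\nabla^2\Lambda(w)(v,v)$. Since $w$ is centred and independent of $v$, (18) shows that its conditional mean is
$$-\tfrac12\mathbb E\nabla^2\Lambda(0)(\xi_i,\xi_i)+O(a^2\,\mathbb E\,\mathcal E(\xi_i)).$$
The second-order terms cancel. Sum over $i$. ∎

Next we show that $\overline{\mathcal I}$ controls $\overline{\mathcal E}$. Define the linear forms
$$\mathcal V_y(w)=\sum_j\partial_{T_jw}q_j(y),\qquad \mathcal V^0_y(w)=\sum_j\partial_{T_jw}q^0_j(y),$$
and put
$$\Gamma=\mathbb E\,\mathcal V^0_{y(x)+\sqrt sG}\big(Z+\sqrt sG\big).$$

**Proposition 7.** $\quad\overline{\mathcal E}\lesssim\overline{\mathcal I}+R_3+|\Gamma|/\tau$.

*Proof.* We have $q_jB_j(u)=2q_j(\partial_u\psi_j)^2-\nabla^2q_j(u,u)$ and $\partial_{T_jw}\psi_j=D_j(T_jw)$. Because $T_jG$ and $G_j$ are independent and centred,
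$$\mathbb E_GD_j(T_jG)^2\le\mathbb E_GD_j(G)^2,\qquad \mathbb E_G\nabla^2q_j(T_jG,T_jG)=\mathbb E_G\nabla^2q_j(T_jG,G).$$
Setting $\mathcal A_x(w)=\sum_j\nabla^2q_j(y(x))(T_jw,w)$, we obtain
$$\widetilde{\mathcal B}\le2\widetilde{\mathcal I}-\widetilde{\mathcal A}.\tag{19}$$

We compute $\widetilde{\mathcal A}$ by integration by parts. Fix $i$, and write $y=y(x^{(i)})$, $w=\alpha_i\xi_i$ and $y(x)=y+w+h$. With $\mathcal E=\mathcal E_{x^{(i)}}$, Lemma 3, (10) and Lemma 5(a) give
$$\begin{aligned}
|\mathcal V_{y+w+h}(w)-\mathcal V_{y+w}(w)|&\lesssim\textstyle\sum_jq_j\sqrt{B_j(T_jw)B_j(h)}\lesssim|\eta|\,\mathcal E(w),\\
|\mathcal V_{y+w}(w)-\mathcal V_y(w)-\mathcal A_{x^{(i)}}(w)|&\lesssim a\,\mathcal E(w),\\
|\mathcal A_x(\xi_i')-\mathcal A_{x^{(i)}}(\xi_i')|&\lesssim a\big(\mathcal E(\xi'_i)+\mathcal E(w)\big).
\end{aligned}$$
The last two lines use $\beta_j(T_ju)\le\beta_j(u)$. Moreover, $\mathbb E\,\mathcal V_y(w)=0$ and $\mathbb E\mathcal A_{x^{(i)}}(w)=t\,\mathbb E\mathcal A_{x^{(i)}}(\xi_i')$. Summing over $i$,
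$$\mathbb E\,\mathcal V^0_{y(x)+\sqrt sG}(Z)=\mathbb E\,\mathcal V_{y(x)}(Z)=t\tau\widetilde{\mathcal A}+O(|\eta|\tau\overline{\mathcal E}).$$
Gaussian integration by parts, conditionally on $x$, gives
$$\mathbb E\,\mathcal V^0_{y(x)+\sqrt sG}(\sqrt sG)=s\widetilde{\mathcal A}.$$
Since $t\tau+s=\tau$, we conclude that $\widetilde{\mathcal A}=\Gamma/\tau+O(|\eta|\overline{\mathcal E})$.

Lemma 5(c) gives $\widetilde{\mathcal I}\lesssim\overline{\mathcal I}+a^2\overline{\mathcal E}$. Combining these estimates with (16) and (19),
$$\overline{\mathcal E}\lesssim\overline{\mathcal I}+R_3+|\Gamma|/\tau+|\eta|\,\overline{\mathcal E}.$$
All terms are finite, so the last one can be absorbed when $|\eta|$ is small. ∎

Insert Proposition 7 into Proposition 6. For small $|\eta|$, the gain $\frac{|\eta|}2\overline{\mathcal I}$ dominates the error $O(\eta^2\overline{\mathcal I})$. Hence, for both signs of $\eta$,
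$$\operatorname{sgn}(\eta)\,\Psi'(t)\le C\big(\tau R_3+sR_2+|\Gamma|\big).\tag{20}$$

## 6. Boundary terms and proof of Theorem 1

In this section put
$$v=x+\sqrt sG,\qquad z=z(x),\qquad \omega=F(v+z)-F(v).$$
For $\lambda\ge0$ let $\ell_\lambda(u)=\int_0^1\ell(u-\sigma\lambda)\,d\sigma$. The next lemma shows that moving the thresholds preserves anti-concentration.

**Lemma 8.** *Let $t\in[0,1)$, $\lambda\ge0$, $H=L+\lambda$ and $\mathfrak b=\ell_\lambda(F(v+z))$. Then*
$$\mathbb E[\mathfrak b\,e^{2|\omega|/H}]\lesssim\gamma,\qquad \mathbb E[W^r\mathfrak b]\lesssim\gamma L^{r/2}\quad(r=0,1,2,3).$$

*Proof.* We have $e^{-\omega}=\sum_j\pi_j(v+z)e^{-z_j}$. By Jensen's inequality, $e^{|\omega|}\le\sum_j\pi_j(v+z)e^{|z_j|}$. Since $\ell_\lambda\le e^{\lambda/L}\ell$, (12) and Lemma 2 give
$$\mathbb E[\mathfrak b\,e^{|\omega|}]\le e^{\lambda/L}\sum_j\mathbb E\big[q_j(y)e^{|z_j|}\big]\le e^{\lambda/L}\sum_j\mathbb E\varphi(x_j)\lesssim e^{H}\gamma .$$
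Let $J=\mathbb E[\mathfrak be^{2|\omega|/H}]$. As $e^{2|\omega|/H}\le e^4(1+e^{|\omega|-2H})$, we get
$$J\lesssim\mathbb E\mathfrak b+\gamma<\infty .$$

Treating $\lambda\le L$ and $\lambda>L$ separately shows that $\ell_\lambda(u)\lesssim H^{-1}e^{-|u|/H}$. Hence $\mathfrak b\lesssim H^{-1}e^{-|F(v)|/H}e^{|\omega|/H}$. By Cauchy–Schwarz and Lemma 2,
$$\mathbb E[W^r\mathfrak b]\lesssim\big(H^{-1}\mathbb E[W^{2r}e^{-|F(v)|/H}]\big)^{1/2}J^{1/2}\lesssim L^{r/2}\sqrt{\gamma J}.$$
The case $r=0$ gives $J\lesssim\sqrt{\gamma J}+\gamma$. So $J\lesssim\gamma$, and both claims follow. ∎

**Lemma 9.** *For $r=2,3$, $\ R_r\lesssim\gamma\min\{1,L/s\}^{r/2}$.*

*Proof.* Lemma 8 with $\lambda=0$ gives $R_r\le\mathbb E\sum_jq_j\lesssim\gamma$. So assume $s\ge L$. It suffices to show that $\mathbb E\sum_jq_jb_j^{r/2}\lesssim\gamma L^{r/2}$, and the terms with $b_j\le10L$ satisfy this bound.

Let $H=2L+\sqrt s$, so that $H\le3L\sqrt s$. For all $u$,
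$$e^{|u|/H}\varphi(u)\le\mathbb E\big[e^{|G_1|}\,e^{|u+\sqrt sG_1|/2L}\,\ell(u+\sqrt sG_1)\big]\lesssim s^{-1/2}\int e^{|u'|/2L}\ell(u')\,du'\lesssim s^{-1/2}.$$
If $b_j>10L$, then $q_j=s^{-1/2}e^{1-b_j}$ and (12) give
$$q_jb_j^{3/2}\lesssim e^{-4L}s^{-1/4}\sqrt{\varphi(x_j)}\lesssim e^{-4L}s^{-1/2}e^{-|x_j|/2H}.$$
Since $H\ge\sqrt s$, Lemma 2 gives $\mathbb Ee^{-|x_j|/2H}\lesssim\mathbb Ee^{-|v_j|/2H}\lesssim\gamma H$. So these terms contribute $O(ke^{-4L}L\gamma)=O(\gamma)$ in total. ∎

**Lemma 10.** $\quad|\Gamma|\lesssim\gamma L\sqrt{\tau/s}$.

*Proof.* *Step 1: reduction to pairs.* Since $\partial_lq_j^0=-\partial_j\partial_lf^0$ is symmetric in $j$ and $l$,
$$\mathcal V^0(w)=-\sum_{j<l}(1-\Sigma_{jl})(w_j+w_l)\,\partial_j\partial_lf^0 .$$
For $j\ne l$ we have $\partial_j\partial_lf^0=\chi'(F)\,\pi_j\pi_l\,\ell(F)\ge0$. For $w=Z+\sqrt sG$,
$$|w_j+w_l|\le\sqrt L\,M+\sqrt{2\tau(1+\Sigma_{jl})}\,\big(M+\|\Pi_{jl}Y\|_2\big).$$
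By Lemma 8, the first term contributes $O(\sqrt L\,\mathbb E[W\ell(F(v+z))])=O(\gamma L)$ to $|\Gamma|$. It remains to prove that
$$\Xi:=\sum_{j<l}(1-\Sigma_{jl})\sqrt{1+\Sigma_{jl}}\;\mathbb E\big[(M+\|\Pi_{jl}Y\|_2)\,\partial_j\partial_lf^0(y+\sqrt sG)\big]\lesssim\frac{\gamma L}{\sqrt s}.$$

*Step 2: passing to polytopes.* There is a random vector $\zeta$ with a density such that $f^0(y)=\mathbb P(y+\zeta\le0)$. To construct it, let $\mathsf E$ be standard exponential, and let $\mathsf S$ be positive stable with $\mathbb Ee^{-u\mathsf S}=e^{-u^{1/L}}$. Let $\zeta_j$ be $\log(\mathsf E^L\mathsf S)$ plus a standard Gumbel variable, with all these ingredients independent. Then
$$\mathbb P(y+\zeta\le0)=\mathbb E\exp\big(-\mathsf E^L\mathsf S\,e^{F(y)}\big)=\mathbb E\exp\big(-\mathsf E\,e^{F(y)/L}\big)=f^0(y).$$

Take $\zeta$ independent of $(Z,Y)$. Given $Z$ and $\zeta$, let $c=-(y+\zeta)/\sqrt s$ and
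$$P=\{u\in\mathbb R^k:\langle\nu_m,u\rangle\le c_m\text{ for all }m\}.$$
Let $P_{jl}$ be the ridge of $P$ on which constraints $j$ and $l$ are tight. On this ridge $\Pi_{jl}u$ equals a fixed point $o_{jl}$. Put
$$\mathfrak p_{jl}=\mathbb P(Y\in P\mid\Pi_{jl}Y=o_{jl}).$$
The density of $(G_j,G_l)$ at $(c_j,c_l)$ is $e^{-\|o_{jl}\|_2^2/2}\big/\big(2\pi\sqrt{1-\Sigma_{jl}^2}\big)$.

Write $\partial_j\partial_lf^0$ as an integral of the density of $\zeta$ over the other $k-2$ coordinates. Then change variables from $(G_j,G_l)$ to $(\zeta_j,\zeta_l)$. By Fubini's theorem,
$$\Xi=\frac1{2\pi s}\,\mathbb E\sum_{j<l}(M+\|o_{jl}\|_2)\sqrt{1-\Sigma_{jl}}\;e^{-\|o_{jl}\|_2^2/2}\,\mathfrak p_{jl}.\tag{21}$$

*Step 3: normal cones.* Let $h_{jl}=(\sqrt L+\|o_{jl}\|_2)^{-1}$ and
$$\Omega_{jl}=P_{jl}+\{u=\sigma\nu_j+\sigma'\nu_l:\ \sigma,\sigma'>0,\ \|u\|_2\le h_{jl}\}.$$
These sets are pairwise disjoint. Indeed, nearest-point projection onto $P$ recovers $u$, and $u$ determines $\{j,l\}$ by linear independence.

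The sector in this definition has angle $\arccos\Sigma_{jl}\ge\sqrt{1-\Sigma_{jl}}$. Since $h_{jl}\le1$ and $h_{jl}\|o_{jl}\|_2\le1$,
$$\mathbb P_Y(Y\in\Omega_{jl})\gtrsim h_{jl}^2\sqrt{1-\Sigma_{jl}}\;e^{-\|o_{jl}\|_2^2/2}\,\mathfrak p_{jl}.$$
On the event $Y\in\Omega_{jl}$ we have
$$(M+\|o_{jl}\|_2)\,h_{jl}^{-2}\lesssim W^3,\qquad 0<\max_m(G_m-c_m)\le L^{-1/2}.$$
Let $\lambda=\sqrt{s/L}$. Insert these bounds into (21) and integrate out $\zeta$. By Lemma 8,
$$\Xi\lesssim\frac1s\,\mathbb E\big[W^3\,\mathbf 1\{0<\max_m(v+z+\zeta)_m\le\lambda\}\big]=\frac\lambda s\,\mathbb E\big[W^3\ell_\lambda(F(v+z))\big]\lesssim\frac{\gamma L}{\sqrt s}.\qquad∎$$

**Proof of Theorem 1.** Integrate (20), using Lemmas 9 and 10:
$$\operatorname{sgn}(\eta)\big(\Psi(1)-\Psi(0)\big)\le C\gamma\Big(\int_0^\infty\min\{1,L/s\}^{3/2}ds+L+L\int_0^1\frac{dt}{\sqrt{1-t}}\Big)\lesssim\gamma L .$$

At $t=1$ we have $U=f^0(x+z)+\eta\sum_jq_j$. Since $f^0$ is decreasing in each coordinate and $\eta z\le0$,
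$$\operatorname{sgn}(\eta)\big(\mathbb Ef^0(S-\theta)-\Psi(1)\big)\le0 .$$

At $t=0$, use $|f^0(v+z)-f^0(v)|\le|\omega|e^{|\omega|/L}\ell(F(v+z))$. Lemma 8 with $\lambda=0$ gives
$$\big|\Psi(0)-\mathbb Ef^0(\sqrt\tau G-\theta)\big|\le\mathbb E\big[(Le^{2|\omega|/L}+1)\,\ell(F(v+z))\big]\lesssim\gamma L .$$

Adding these three estimates, for each sign of $\eta$, we obtain
$$\big|\mathbb Ef^0(S-\theta)-\mathbb Ef^0(\sqrt\tau G-\theta)\big|\lesssim\gamma L .$$
Finally, $|f^0(y)-\mathbf 1\{y\le0\}|\le e^{1-|F(y)|/L}$ for all $y$. So Lemma 2, at $t=0$ and $t=1$, gives (4). Since $\gamma=\delta g/a$ and $a$ is an absolute constant, the theorem follows. ∎

## 7. Proof of Theorem 2

Here $L\asymp\log k$, and $X_1,X_2,\dots$ are independent with law $\mu$.

### Upper bound

For signs and $p=\infty$, apply Theorem 1 to $\xi_i=(w_{ji}X_i)_{j\le k}$.

Now let $p<\infty$. There is a constant $A\ge1$ such that, for all $u>0$,
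$$\log\mathbb E\exp\big(u|X_1|\mathbf 1\{u|X_1|>1\}\big)\le Au^p,\qquad \mathbb E\big[u^2X_1^2\,\mathbf 1\{u|X_1|>1\}\big]\le Au^p .\tag{22}$$
For signs we can take $A=1$. For subgaussian $\mu$, the first expression is at most $u^p\,\mathbb E[|X_1|^pe^{|X_1|}]$ when $u\le1$, and at most $C_\mu u^2$ when $u>1$. The second is at most $u^p\,\mathbb E|X_1|^p$. The constants below depend only on $A$.

Put $\delta=\kappa L^{-1/p}$. We must bound the error by $O(\delta L^{3/2})$, and may assume that this quantity is small. Write $w_{ji}X_i=\xi_{ij}+\varrho_{ij}$, where $\xi_{ij}$ is the centred version of $w_{ji}X_i\mathbf 1\{|w_{ji}X_i|\le\delta\}$. Let $S=\sum_i\xi_i$ and $R=\sum_i\varrho_i$. Since $\sum_i|w_{ji}/\delta|^p\le L$, (22) and Jensen's inequality give
$$\|\xi_i\|\le2\delta,\qquad \mathbb E\|R\|\le2\delta(AL+\log k),\qquad \operatorname{Var}R_j\le A\delta^2L .$$
In particular, $\operatorname{Var}S_j\in[1/4,4]$.

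Let $(S',R')$ be centred Gaussian with the same covariance as $(S,R)$. Then $\mathbb E\|R'\|\lesssim\delta L$. After rescaling the coordinates, Theorem 1 gives
$$|\mathbb P(S\le\theta)-\mathbb P(S'\le\theta)|\lesssim\delta L^{3/2}.$$

It remains to restore $R$ and $R'$. As in Lemma 2, split $[n]$ into two sets, each carrying at least a third of every $\operatorname{Var}S_j$. Write $R=R^{(1)}+R^{(2)}$ accordingly. Then
$$|\mathbb P(S+R\le\theta)-\mathbb P(S\le\theta)|\le\sum_{m=1}^2\mathbb P\big(|\max_j(S_j-\theta_j)|\le2\|R^{(m)}\|\big).$$
Condition on the $m$-th half, and apply Lemma 1 to the other half of $S/(2\delta)$. That half has variances $\gtrsim\delta^{-2}$ and, by Bernstein's inequality, expected norm $O(\sqrt L/\delta)$. Since $F$ is within $L$ of the maximum, the $m$-th term is
$$\lesssim\sqrt L\,\big(\mathbb E\|R^{(m)}\|+\delta L\big)\le\sqrt L\,\big(\mathbb E\|R\|+\delta L\big)\lesssim\delta L^{3/2}.$$
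The same argument applies to $(S',R')$, written as a sum of two i.i.d. Gaussian halves. The vector $S'+R'$ has covariance $(\langle w_j,w_l\rangle)_{j,l}$, so the upper bound follows.

### Lower bound

We combine the $\ell_1$-ball example of [HKM] with a maximum of independent blocks. Lower bounds for general arrays are given in [CCKK26].

Let $r=\max\{1,\lfloor\frac12\log_2k\rfloor\}$ and $m=2^{r-1}$. Put $\lambda=\min\{\kappa r^{-1/p}/2,\ c_0r^{-3/2}\}$, where $c_0$ is a small absolute constant. Let $\Phi$ be the standard normal distribution function, let $H=\Phi^m$, and let $u$ satisfy $H(u)=1/2$. In dimension $mN+r$, consider
$$K=\Big\{\max_{b\le m}\frac1{\sqrt N}\sum_{i\le N}x_{b,i}+\lambda\sum_{i\le r}|x_i|\le u+\lambda r\Big\}.$$
This is an intersection of $m2^r\le k$ halfspaces. Their normals have $\ell_2$ norm at least 1 and $\ell_p$ norm at most $N^{1/p-1/2}+\lambda r^{1/p}$. So $K$ is admissible for all large $N$.

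As $N\to\infty$, the measure of $K$ on the cube tends to $H(u)$. Its Gaussian measure is $\mathbb EH(u+\lambda Q)$, where $Q=\sum_{i\le r}(1-|Y_i|)$ and the $Y_i$ are independent standard normals. We have $\mathbb EQ\ge r/5$ and $\mathbb EQ^2\le r^2$.

Since $1-\Phi(u)\asymp1/m$, Mills' ratio gives $H'(u)\ge c\sqrt r$. For any $x$, with $v=m(1-\Phi(x))$, it also gives
$$|H''(x)|\lesssim(v+v^2)e^{-v}\log(em/v)\lesssim r .$$
Taylor's theorem now yields, for $c_0$ small enough,
$$\mathbb EH(u+\lambda Q)-H(u)\ge\tfrac c5\lambda r^{3/2}-C\lambda^2r^3\gtrsim\lambda r^{3/2}\asymp\min\{1,\kappa(\log k)^{3/2-1/p}\}.\qquad∎$$
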